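# Strong approximation over rings with infinitely many units

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal O_S$ be a ring of $S$-integers in a number field $K$, and assume that it has infinitely many units. The bounded generation of $\mathrm{SL}(2,\mathcal O_S)$, due to Carter, Keller, and Paige, says that certain affine varieties have $\mathcal O_S$-points. We prove a general local-global principle for varieties of this kind.

Let $X$ be a smooth, geometrically simply connected variety that has an open subset isomorphic to $\mathbb G_m^r$. We show that the Brauer–Manin obstruction is the only obstruction to the existence of $\mathcal O_S$-points on $X$, and to strong approximation off $S$. The torus is not assumed to act on $X$.

The theorem applies to cluster varieties. After a finite extension of $K$, it applies to every log K3 surface with maximal boundary, and so to the smooth Markoff surfaces. It is false without the assumption on units.

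**Contents.** 1. Introduction. 2. Preliminaries. 3. Simultaneous congruences. 4. Proof of the main theorem. 5. Applications.

## 1. Introduction

A theorem of Carter, Keller, and Paige, presented by Morris in [Mo], asserts that the elementary matrices boundedly generate a finite-index subgroup of $\mathrm{SL}(2,\mathcal O_S)$ whenever $\mathcal O_S$ has infinitely many units. This is a statement about Diophantine equations. The ways of writing a given matrix as a product of a given number of elementary matrices are the integral points of an affine variety. For five factors, and a matrix with lower left entry $c\ne0$, the variety is the cubic surface
$$xyz=c-x-y .$$

This is a log K3 surface, and for such surfaces the usual methods of producing integral points do not apply. One would like to know which feature of these varieties makes bounded generation possible, and whether a local-global principle lies behind it. We show that it is enough for the variety to be simply connected and to contain a split torus as an open set.

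**(1.1) Definition.** Let $X$ be a variety over a number field $K$, and let $S$ be a finite set of places that contains the archimedean ones. For a subgroup $B$ of $\operatorname{Br}X$, let $X(\mathbb A_K)^B$ be the set of adelic points $(x_v)$, such that
$$\sum_v\operatorname{inv}_v\beta(x_v)=0\quad\text{for all }\beta\in B .$$
This set contains $X(K)$. We say that $B$ *controls strong approximation off $S$* if $X(K)$ is dense in the image of $X(\mathbb A_K)^B$ in $X(\mathbb A_K^S)$, the space of adelic points with the components at $S$ omitted.

**(1.2) Theorem.** *Suppose*

- *$X$ is a smooth variety over a number field $K$,*
- *$X_{\overline K}$ is simply connected,*
- *some open subset of $X$ is isomorphic over $K$ to $\mathbb G_m^r$, and*
- *$\mathcal O_S$ has infinitely many units (that is, $\#S\ge2$).*

*Then $\operatorname{Br}X$ controls strong approximation off $S$. Indeed, some finite subgroup $B_X$ of $\operatorname{Br}X$, independent of $S$, already does so.*

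**(1.3) Remark.**

1. Let $\mathcal X$ be any model of $X$ over $\mathcal O_S$. The theorem implies that $\mathcal X(\mathcal O_S)\neq\emptyset$ if and only if $\prod_{v\in S}X(K_v)\times\prod_{v\notin S}\mathcal X(\mathcal O_v)$ has a point orthogonal to $B_X$.
2. The assumption on units cannot be omitted (see (5.2)).
3. If the torus acts on $X$, extending its action on itself, the conclusion is known without that assumption [CX, We]. The varieties that interest us here have no such action.

**(1.4) Corollary.** *Let $X$ be as in (1.2), and let $\mathcal X$ be a model of $X$. For all sufficiently large $S$, the set $\mathcal X(\mathcal O_S)$ is dense in $\prod_{v\notin S}\mathcal X(\mathcal O_v)$. In particular, it maps onto $\mathcal X(\mathcal O_S/\mathfrak q)$ for every nonzero ideal $\mathfrak q$, and it is not thin.*

A *log K3 surface with maximal boundary* is a geometrically simply connected surface $Y\smallsetminus D$, where $Y$ is a smooth projective surface that is rational over $\overline K$, and $D$ is a singular nodal anticanonical curve.

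**(1.5) Corollary.** *The conclusions of (1.2) and (1.4) hold for each of the following.*

1. *The smooth locus of a hypersurface $z_1\cdots z_r\,y=F(z_1,\dots,z_r)$, if each polynomial $F|_{z_j=0}$ has an irreducible factor of multiplicity one that is not a variable.*
2. *The smooth locus of the spectrum of a finitely generated cluster algebra with coefficients in $K^\times$, if its exchange matrix has no zero column.*
3. *The complement of a triangle of lines in a smooth cubic surface whose 27 lines are defined over $K$. An example is the Markoff surface $x^2+y^2+z^2-xyz=k$, when $k$ and $k-4$ are nonzero squares in $K$.*
4. *Any log K3 surface with maximal boundary, over every number field that contains a certain finite extension of $K$.*

Here is an outline of the proof of (1.2).

1. A point of the torus is integral on $X$ if, at each prime where its coordinates are not units, it is close to one of the boundary divisors. This reduces the problem to finding numbers $Y_1,\dots,Y_s$, each of which has a prescribed residue modulo the prime factors of all the others.
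2. The Brauer–Manin condition removes the constraints that the reciprocity laws impose on such a system (§4).
3. The system is circular, because each new prime factor brings new conditions. We solve it with three layers of primes (§3). The second layer settles the conditions at the first. A sieve ensures that the first layer can settle the conditions at the later ones, modulo the first power of each prime. The third layer deals with higher powers, up to a bounded depth.
4. A unit of infinite order supplies all of the remaining $p$-adic precision, without introducing any new prime.

**(1.6) Remark.** The Brauer–Manin obstruction for integral points was introduced in [CTX]. Harpaz gave sufficient conditions for integral points on certain log K3 surfaces fibred in conics [Hp2], and showed that integral points on log K3 surfaces over $\mathbb Z$ need not be Zariski dense [Hp1]. For Markoff surfaces over $\mathbb Z$, both the Hasse principle and strong approximation can fail [GS, LM, CTWX]. Ghosh, Meiri, and Sarnak [GMS] found reciprocity obstructions that persist over rings of $S$-integers, and raised the question of what else can happen there. For the weaker property of not being thin, see [CZ, Co]. We are not aware of an earlier unconditional theorem showing that the Brauer group controls strong approximation on a log K3 surface.

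Several ideas in the proof are borrowed. Solving congruences with powers of a unit goes back to Cooke and Weinberger [CW] (see also [MRS]). Playing primes with coprime exponents against each other is the method of Carter and Keller [CK]. Lemma 2.6 is a form of the argument of Gupta and Murty [GM]. The count of products in Step 3 of §3 adapts an argument of Lenstra [Le].

**(1.7) Remark.** The torus must be split over $K$. Thus we say nothing about a Markoff surface over $\mathbb Q$ with general $k$. We also do not treat varieties with nontrivial fundamental group, or function fields.

## 2. Preliminaries

### §2A. Notation

Varieties are separated and geometrically integral. Models are separated schemes of finite type over a ring of $S$-integers.

**(2.1) Notation.**

1. $\mu$ is the number of roots of unity in $K$. We write $(\ ,\ )_v$ for the Hilbert symbol of order $\mu$ on $K_v$, and $(\ ,\ )_\mu$ for the corresponding cyclic algebra.
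2. $T=\mathbb G_m^r$, with coordinates $z=(z_1,\dots,z_r)$.
3. For $m,w\in\mathbb Z^r$ and a scalar $y$, we put $z^m=\prod_i z_i^{m_i}$ and $y^w=(y^{w_1},\dots,y^{w_r})\in T$.
4. A set $\Sigma$ of places of $\mathbb Q$ is identified with the set of places above it in any number field $L$. We write $\mathcal O_{L,\Sigma}$ for the ring of $\Sigma$-integers, and $L_\Sigma=\prod_{v\in\Sigma}L_v$.

### §2B. The boundary of the torus

Let $X$ be a smooth variety that contains $T$ as an open set, and let $\mathcal X$ be a model. A *boundary divisor* is a prime divisor $D$ of $X_{\overline K}$ that does not meet $T$. Put
$$w(D)=(\operatorname{ord}_Dz_1,\dots,\operatorname{ord}_Dz_r)\in\mathbb Z^r .$$

**(2.2) Lemma.** *$X_{\overline K}$ is simply connected if and only if the vectors $w(D)$ generate $\mathbb Z^r$.*

*Proof.* The fundamental group of $X_{\overline K}$ is a quotient of that of $T_{\overline K}$. So it is nontrivial if and only if, for some prime $\ell$ and some $m\notin\ell\mathbb Z^r$, the cover obtained by adjoining an $\ell$th root of $z^m$ is étale over $X_{\overline K}$. By purity of the branch locus, this means that $\ell$ divides $m\cdot w(D)$ for all $D$. Such $\ell$ and $m$ exist exactly when the $w(D)$ fail to generate. ∎

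**(2.3) Lemma.** *Let $D$ be a boundary divisor and $w=w(D)$. There is a point $P\in T(\overline K)$ with the following property. If $L$ is a sufficiently large number field, then, for almost all primes $\mathfrak P$ of $L$ and every nonzero $\tau\in\mathfrak P\mathcal O_{\mathfrak P}$, there exists $u\in T(\mathcal O_{\mathfrak P})$, such that*
$$u\equiv P \bmod \tau\qquad\text{and}\qquad \tau^wu\in\mathcal X(\mathcal O_{\mathfrak P}).$$

*Proof.* Choose a general point $e$ of $D$. It has an affine neighborhood $W$, on which $D$ is defined by a smooth function $\phi\colon W\to\mathbb A^1$, and such that $W\smallsetminus D\subseteq T$. The functions $z_i/\phi^{w_i}$ are units on $W$, so they define a morphism $u\colon W\to T$. Let $P=u(e)$.

All of this is defined over a number field, and spreads out over almost all of its primes. The fibre $\phi=\tau$ is then smooth over $\mathcal O_{\mathfrak P}$, and $e$ is a point of it modulo $\tau$. By Hensel's Lemma, this lifts to an $\mathcal O_{\mathfrak P}$-point, which has the required form. ∎

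### §2C. Harari's formal lemma

We use the following theorem of Harari [Ha], in the form given in [CTS, Thm. 13.4.1].

> If $\beta\in\operatorname{Br}T$ does not belong to $\operatorname{Br}X$, then, for infinitely many places $v$, there exists $z_v\in T(K_v)\cap\mathcal X(\mathcal O_v)$ with $\beta(z_v)\ne0$.

It has a standard consequence.

**(2.4) Lemma.** *Suppose*

- *$B$ is a finite subgroup of $\operatorname{Br}T$,*
- *$\Sigma_0$ is a finite set of places of $K$, and $z_v\in T(K_v)$ for $v\in\Sigma_0$, and*
- *$\sum_{v\in\Sigma_0}\operatorname{inv}_v\beta(z_v)=0$ for all $\beta\in B\cap\operatorname{Br}X$.*

*Then there are a finite set $\Sigma_1\supseteq\Sigma_0$, and points $z_v\in T(K_v)\cap\mathcal X(\mathcal O_v)$ for $v\in\Sigma_1\smallsetminus\Sigma_0$, such that $\sum_{v\in\Sigma_1}\operatorname{inv}_v\beta(z_v)=0$ for all $\beta\in B$.*

*Proof.* Each point of $T(K_v)\cap\mathcal X(\mathcal O_v)$ defines a character of $B$. Let $C$ be the group generated by the characters that arise for infinitely many $v$. By Harari's theorem, the annihilator of $C$ is contained in $B\cap\operatorname{Br}X$. Hence $C$ contains the character $\beta\mapsto-\sum_{v\in\Sigma_0}\operatorname{inv}_v\beta(z_v)$. Since $C$ is finite, this character is a sum of the generators, and these can be realized at distinct new places. ∎

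### §2D. A sieve

The one deep analytic input is a theorem of Bombieri–Vinogradov type. We state a weakened form of it.

**(2.5) Theorem** (Murty–Murty [MM]). *Let $F$ be a Galois extension of $\mathbb Q$ with group $G$, and let $C$ be a conjugacy class that meets an abelian subgroup of index $k\ge2$. Let $\pi_C(x;d)$ count the primes $p\le x$ with Frobenius class $C$ and $p\equiv1 \bmod d$. Then, for every $M>0$,*
$$\sum_d\left|\pi_C(x;d)-\frac{\#C}{\#G}\,\frac{\operatorname{li}x}{\varphi(d)}\right|\ll\frac{x}{(\log x)^M},$$
*where the sum is over $d\le x^{1/(k+1)}$ with $F\cap\mathbb Q(\zeta_d)=\mathbb Q$.*

It is essential for us that the exponent depends only on $k$, and not on $F$.

**(2.6) Lemma.** *Let $L$ be a Galois extension of $\mathbb Q$ of degree $k$ that contains $\zeta_n$, where $4\mid n$. Put $t=3(k+1)$. Suppose*

- *$m$ is a positive integer, divisible by $n$ and by the primes that ramify in $L$,*
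- *$\mathcal C$ is a ray class of $L$ modulo $m$, such that $(p-1)/n$ is prime to $m$ whenever $p$ lies under a prime of degree one in $\mathcal C$, and*
- *$\Gamma_1,\dots,\Gamma_s$ are free abelian subgroups of $L^\times$ of rank $t$.*

*Then there are $\gg x/(\log x)^2$ primes $p\le x$ that lie under a prime $\mathfrak P\in\mathcal C$ of degree one, such that*

1. *$(p-1)/n$ has no prime factor less than $x^{1/t}$, and*
2. *the image of each $\Gamma_i$ in $(\mathcal O_L/\mathfrak P)^\times$ contains all $n$th powers.*

*Proof.* The ray class field $F$ is Galois over $\mathbb Q$, and is unramified outside $m$. Its abelian subgroup $\operatorname{Gal}(F/L)$ has index $k$, and contains the element that corresponds to $\mathcal C$. So (2.5) applies to all $d$ that are prime to $m$.

Sieve the numbers $p-1$ by the primes less than $x^{1/t}$ that do not divide $m$. The level of distribution is the cube of $x^{1/t}$, so the lower bound of the linear sieve [FI, Ch. 12] leaves $\gg x/(\log x)^2$ primes that satisfy (1).

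Suppose (2) fails for one of them. Then the index of the image of some $\Gamma_i$ is divisible by a prime factor of $(p-1)/n$, so this image has order at most $y=x^{1-1/t}$. By the pigeonhole principle, $\mathfrak P$ divides $\gamma-1$ for some $\gamma\ne1$ in $\Gamma_i$ whose exponents, in a fixed basis, are at most $y^{1/t}$ in absolute value. There are $O(y)$ such $\gamma$, and each $\gamma-1$ has $O(y^{1/t})$ prime divisors. So (2) fails for only $O(x^{1-1/t^2})$ primes. ∎

## 3. Simultaneous congruences

This section contains the arithmetic core of the proof.

**(3.1) Assumption.** Throughout this section:

- $L\supseteq K$ is a finite Galois extension of $\mathbb Q$, with $L\cap\mathbb Q^{\rm ab}=\mathbb Q(\zeta_n)$ and $4\mid n$. Thus $L$ is totally complex, and $\mu\mid n$. We write $N=N_{L/K}$.
- $\Sigma$ is a finite set of places of $\mathbb Q$ that contains $\infty$, the prime divisors of $n$, and the primes that ramify in $L$. The ring $\mathcal O_{L,\Sigma}$ is a principal ideal domain.
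- $c_{ij}$, for $1\le i,j\le s$, are units of $\mathcal O_{L,\Sigma}$ that are $\mu$th powers in $L$.
- $\varepsilon$ is a unit of $\mathcal O_{K,\Sigma}$ of infinite order.
- $U$ is an open subgroup of $K_\Sigma^\times$.

**(3.2) Theorem.** *Suppose $\eta_1,\dots,\eta_s\in K_\Sigma^\times$ satisfy*

- **(A)** *$\eta_j\in\mathcal O_{K,\Sigma}^\times\cdot N(L_\Sigma^\times)$ for all $j$, and*
- **(B)** *$\prod_{v\in\Sigma}(\eta_i,\eta_j)_v=1$ for all $i\ne j$.*

*Then there exist $Y_1,\dots,Y_s\in\mathcal O_{K,\Sigma}$, a positive integer $E$, and disjoint finite sets $\mathcal P_1,\dots,\mathcal P_s$ of primes of $\mathcal O_{L,\Sigma}$ of degree one, with pairwise distinct residue characteristics, such that*

1. *$Y_j\in\eta_jU$,*
2. *the prime divisors of $Y_j$ in $\mathcal O_{K,\Sigma}$ are the primes that lie under $\mathcal P_j$, and*
3. *for each $\mathfrak P\in\mathcal P_j$, the integer $d=\operatorname{ord}_{\mathfrak P}(\varepsilon^E-1)$ is positive, and*
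$$Y_j\equiv0 \bmod \mathfrak P^{d},\qquad Y_i\equiv c_{ij} \bmod \mathfrak P^{d}\quad\text{for all }i\ne j .$$

### §3A. Prime elements

A *prime element* is an element $\Pi$ that generates a prime ideal of $\mathcal O_{L,\Sigma}$ of degree one. We write $p(\Pi)$ for its residue characteristic, and put
$$q(\Pi)=\frac{p(\Pi)-1}{n}.$$
The prime $p(\Pi)$ splits completely in $L$, so we identify all completions above it with $\mathbb Q_p$. The element $N\Pi$ is prime in $\mathcal O_{K,\Sigma}$.

Since ray class groups are finite, we may choose an element
$$\Pi^\sharp=\upsilon\,(N\Pi)^h\in U,\qquad\text{with }h\ge1\text{ and }\upsilon\in\mathcal O_{K,\Sigma}^\times .$$

Let $R$ be the product of the primes in $\Sigma$. Fix an open subgroup $V$ of $L_\Sigma^\times$ with $N(V)\subseteq U$, whose elements are $n$th powers and, at each finite place, are units congruent to $1$ modulo $nR$.

A *congruence condition* $\mathcal K$ involves finitely many rational primes outside $\Sigma$ that split completely in $L$. To each prime of $L$ above them, it assigns an invertible residue class modulo a power of that prime. Weak approximation shows:

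**(3.3)** For every $y\in L_\Sigma^\times$ and every $\mathcal K$, there is a ray class in which each prime of degree one has a generator that lies in $yV$ and satisfies $\mathcal K$. Its modulus involves only the primes of $\Sigma$ and of $\mathcal K$.

In particular, there are infinitely many such generators.

Because $L\cap\mathbb Q^{\rm ab}=\mathbb Q(\zeta_n)$ and $n$ is even, Chebotarev's Theorem provides a prime element $b$ with $q(b)$ prime to $R$. Fix it, and put $\nu=p(b)/N_{L/\mathbb Q}(b)$, which is a $\Sigma$-unit. Every prime element $\Pi\in bV$ satisfies
$$p(\Pi)=\nu\,N_{L/\mathbb Q}(\Pi)\qquad\text{and}\qquad p(\Pi)\equiv p(b) \bmod nR .$$
For all such $\Pi$, we define $\Pi^\sharp$ with the same $\upsilon$ and $h$ as for $b$.

Call $\mathcal K$ *admissible* if, for each rational prime $p$ that it involves, $\nu$ times the product of the residues prescribed above $p$ is not $1$ modulo $p$. The two displayed formulas show:

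**(3.4)** If $\mathcal K$ is admissible, then Lemma 2.6 applies to the ray class that (3.3) attaches to $b$ and $\mathcal K$.

Finally, we need the reciprocity law for the $n$th power residue symbol of $L$. Suppose $\gamma\in\mathcal O_{L,\Sigma}$ generates a squarefree ideal. Then, for all prime elements $\Pi\in bV$ that do not divide $\gamma$,
$$\Big(\frac{\gamma}{\Pi}\Big)=\kappa(\gamma)\prod_{\mathfrak Q\mid\gamma}\Big(\frac{\Pi}{\mathfrak Q}\Big). \tag{3.5}$$
Here $\kappa(\gamma)$ is a product of Hilbert symbols at $\Sigma$. It does not depend on $\Pi$, because $V$ consists of $n$th powers.

### §3B. Proof of Theorem 3.2

By (A), we may write $\eta_j=a_jN(y_j)$, with $a_j\in\mathcal O_{K,\Sigma}^\times$ and $y_j\in L_\Sigma^\times$. Let $t$ be as in (2.6). The set $\mathcal P_j$ will consist of prime elements
$$\Pi_{j,1},\dots,\Pi_{j,t};\qquad\Lambda_j;\qquad\Omega_j .$$
All residue characteristics will be distinct, and larger than both $n+1$ and the exponent $h$ attached to $b$.

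*Step 1. The first layer.* For $j=1,\dots,s$ in turn, choose $\Pi_{j,1}\in y_jb^{-1}V$ and $\Pi_{j,2},\dots,\Pi_{j,t}\in V$. Put
$$Z_j=a_j\,N(\Pi_{j,1}\cdots\Pi_{j,t}).$$
We can arrange that
$$Z_i\not\equiv\nu c_{ij} \bmod \Pi_{j,k}\qquad\text{whenever }i\ne j. \tag{3.6}$$
For $i<j$, this excludes only finitely many choices of $\Pi_{j,k}$, because $Z_i$ is not a $\Sigma$-unit and so differs from $\nu c_{ij}$. For $i>j$, it is achieved by a congruence condition on $\Pi_{i,t}$.

Let $\Gamma_j$ be the group generated by $\Pi_{j,1}^\sharp,\dots,\Pi_{j,t}^\sharp$. It is free abelian of rank $t$. Put
$$e=\prod_{j,k}\bigl(p(\Pi_{j,k})-1\bigr),\qquad d(\Pi_{j,k})=\operatorname{ord}_{\Pi_{j,k}}(\varepsilon^e-1).$$

*Step 2. The second layer.* For $j=1,\dots,s$ in turn, we choose $\Lambda_j\in bV$ so that $Y_j^\circ=Z_j\,N\Lambda_j$ has these properties:

- **(a)** $Y_j^\circ\equiv c_{ji}$ modulo $\Pi_{i,k}^{d(\Pi_{i,k})}$, for all $i\ne j$ and all $k$;
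- **(b)** $Y_j^\circ/c_{ji}$ is an $n$th power modulo $\Lambda_i$, for $i<j$;
- **(c)** $Y_i^\circ/c_{ij}$ is an $n$th power modulo $\Lambda_j$, for $i<j$.

Note that $Y_j^\circ\in\eta_jN(V)$.

To obtain (a), give $\Lambda_j$ the residue $c_{ji}/Z_j$ at $\Pi_{i,k}$, and the residue $1$ at the other primes above $p(\Pi_{i,k})$. This is admissible, by (3.6). Condition (b) is imposed in the same way. There the residue at $\Lambda_i$ is determined only up to $n$th powers, so it can be chosen to be admissible. Call the resulting congruence condition $\mathcal K$.

We now modify $\mathcal K$ to obtain (c). Fix $i<j$, and put $\gamma=Y_i^\circ/c_{ij}$. By (3.5), the symbol $\big(\frac{\gamma}{\Lambda_j}\big)$ has the same value $\xi$ for all prime elements $\Lambda_j\in bV$ that satisfy $\mathcal K$.

**Claim.** *$\xi$ is a $\mu$th power in the group $\langle\zeta_n\rangle$.*

Take one such $\Lambda_j$, with new residue characteristic, and apply the product formula in $K$ to the symbols $(Y_i^\circ,Y_j^\circ)_v$.

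- The product over $\Sigma$ is $1$, by (B).
- At each prime divisor of $Y_i^\circ$, the number $Y_j^\circ$ is a $\mu$th power. This follows from (a) and (b), since $c_{ji}$ is a $\mu$th power.
- At each prime divisor of $Z_j$, the number $Y_i^\circ$ is a $\mu$th power, by (a) for the index $i$.
- At all other places, except $N\Lambda_j$, the symbol is a tame symbol of units.

Hence the symbol at $N\Lambda_j$ is also trivial. So $Y_i^\circ$, and therefore $\gamma$, is a $\mu$th power modulo $\Lambda_j$. This proves the claim.

Let $\Pi=\Pi_{i,1}$, let $g\in\operatorname{Gal}(L/K)$, and let $u$ be a rational integer prime to $p(\Pi)$. Multiply the residue prescribed at $\Pi$ by $u$, and the residue prescribed at $g\Pi$ by $u^{-1}$. This does not change the residues of $N\Lambda_j$ or of $N_{L/\mathbb Q}\Lambda_j$, so it preserves (a), (b), and admissibility. By (3.5), it multiplies $\xi$ by $\zeta/g(\zeta)$, where $\zeta=\big(\frac{u}{\Pi}\big)$ is an arbitrary element of $\langle\zeta_n\rangle$.

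The subgroup of $\langle\zeta_n\rangle$ fixed by $\operatorname{Gal}(L/K)$ has order $\mu$. Hence the elements $\zeta/g(\zeta)$ generate the subgroup of $\mu$th powers. So a sequence of these modifications makes $\xi=1$. They have no effect on the symbols for other values of $i$. Thus we obtain an admissible condition that implies (a), (b), and (c).

By (3.4), we may choose $\Lambda_j$ to satisfy this condition and, in addition, so that

- every prime factor of $p(\Lambda_j)\,q(\Lambda_j)$ is larger than all residue characteristics chosen earlier, and
- the image of each $\Gamma_i$ modulo $\Lambda_j$ contains all $n$th powers.

*Step 3. The third layer.* Say that $\gamma$ is *generic* at a prime element $\Theta$ if $\gamma$ is a unit there and $\gamma^{p(\Theta)-1}\not\equiv1 \bmod \Theta^2$. We choose $\Omega_1,\dots,\Omega_s\in bV$, such that, for all $i\ne j$:

- **(d)** $Y_i^\circ/c_{ij}$ is an $n$th power modulo $\Omega_j$;
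- **(e)** $\Omega_j^\sharp$ is generic at $\Lambda_i$;
- **(f)** the image of $\Gamma_i$ modulo $\Omega_j$ contains all $n$th powers, and every prime factor of $p(\Omega_j)q(\Omega_j)$ is larger than all residue characteristics in the first two layers;
- **(g)** $p(\Omega_j)q(\Omega_j)$ is prime to $p(\Omega_i)q(\Omega_i)$, and $\Omega_j^\sharp$ is generic at $\Omega_i$.

For each $j$, properties (d) and (e) follow from a suitable admissible congruence condition on $\Omega_j$. Indeed, (e) is arranged by the choice of a residue modulo $\Lambda_i^2$. Once all other residues are fixed, (3.5) shows that (d) prescribes the residue at $\Pi_{i,1}$ only up to $n$th powers.

So, for large $x$, (3.4) provides a set $\mathcal W_j$ of $\gg x/(\log x)^2$ candidates that satisfy (d), (e), and (f). We may assume that their residue characteristics are distinct and lie between $x/(\log x)^3$ and $x$. Multiplying by units from a subgroup of finite index in $\mathcal O_L^\times$, we may also assume that all conjugates of each candidate $\Omega$ are $O(x^{1/[L:\mathbb Q]})$. Then the elements $N\Omega$ lie in a fixed fractional ideal of $K$, and their conjugates are $O(x^{1/[K:\mathbb Q]})$.

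Fix $\Omega_i\in\mathcal W_i$. Let $p=p(\Omega_i)$, and let $\mathfrak p$ be the prime of $K$ under $\Omega_i$. We count the $\Omega_j\in\mathcal W_j$ for which (g) fails.

The integer $p\,q(\Omega_i)$ has at most $t+1$ prime factors, each at least $x^{1/t}$. So coprimality fails for $O(x^{1-1/t})$ candidates.

Let $\mathcal B$ be the set of the remaining candidates $\Omega$ for which $\Omega^\sharp=\upsilon(N\Omega)^h$ is not generic at $\Omega_i$. Since $p\nmid h$, the elements $N\Omega$ with $\Omega\in\mathcal B$ lie in one coset of the subgroup of order $p-1$ in $(\mathcal O_K/\mathfrak p^2)^\times$. So the products of two of them fall into at most $p-1$ residue classes modulo $\mathfrak p^2$.

These products have conjugates of size $O(x^{2/[K:\mathbb Q]})$. Two distinct products in the same class differ by an element of norm $\gg p^2$, so their distance in $K\otimes\mathbb R$ is $\gg p^{2/[K:\mathbb Q]}$. Hence each class contains $O(x^2/p^2)$ of them. Different unordered pairs have different products, so
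$$(\#\mathcal B)^2\ll p\cdot\frac{x^2}{p^2}\le x(\log x)^3 .$$

Thus (g) fails for a proportion of $\mathcal W_j$ that tends to $0$, uniformly in $\Omega_i$. For large $x$, some element of $\mathcal W_1\times\dots\times\mathcal W_s$ therefore satisfies (g) for all $i\ne j$.

*Step 4. The exponents.* Call the $\Lambda_j$ and $\Omega_j$ the *late* primes. For late $\Theta$, the integers $p(\Theta)q(\Theta)$ are prime to each other, to $n$, to $e$, and to each $p(\Pi_{j,k})$. Put
$$E=e\prod_{\Theta\text{ late}}q(\Theta),\qquad d(\Theta)=\operatorname{ord}_\Theta(\varepsilon^E-1)\quad\text{for all }\Theta\in\textstyle\bigcup_j\mathcal P_j .$$
Each $d(\Theta)$ is positive, because $n\mid e$. On the first layer, this agrees with the definition in Step 1, because $E/e$ is prime to $p(\Pi_{j,k})$.

Fix $i$, and consider the finite abelian group
$$G=\prod_{j\ne i}\ \prod_{\Theta\in\mathcal P_j}\bigl(\mathcal O_{L,\Sigma}/\Theta^{d(\Theta)}\bigr)^\times .$$
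Let $\alpha\in G$ have component $c_{ij}/Y_i^\circ$ at each $\Theta\in\mathcal P_j$. Let $H$ be the subgroup of $G$ generated by the images of $\Gamma_i$ and $\Omega_i^\sharp$. We show that $\alpha\in H$, by considering the $\ell$-primary part of $G$ for each prime $\ell$.

- Suppose $\ell$ divides $q(\Theta)$ for a late $\Theta$ that occurs in $G$. Then the $\ell$-primary part of $G$ is that of the residue field at $\Theta$. It is contained in $H$, because $\Gamma_i$ yields all $n$th powers there.
- Suppose $\ell=p(\Theta)$ for a late $\Theta$ that occurs in $G$. Then the $\ell$-primary part of $G$ is the group of units congruent to $1$ modulo $\Theta$. It is contained in $H$, because $\Omega_i^\sharp$ is generic at $\Theta$.
- For every other $\ell$, the $\ell$-primary part of $\alpha$ is trivial. On the first layer, this is (a). At a late $\Theta$, it holds because (b), (c), and (d) show that the order of $\alpha$ modulo $\Theta$ divides $q(\Theta)$.

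Hence there are integers $k_\Theta$, such that
$$Y_i=Y_i^\circ\prod_{\Theta\in\mathcal P_i}(\Theta^\sharp)^{k_\Theta}$$
satisfies $Y_i\equiv c_{ij}$ modulo $\Theta^{d(\Theta)}$ for all $j\ne i$ and all $\Theta\in\mathcal P_j$. Adding a multiple of $\#G$ to each exponent, we may assume $k_\Theta\ge d(\Theta)$. Since each $\Theta^\sharp$ lies in $U$, the numbers $Y_1,\dots,Y_s$ have all of the required properties. ∎

## 4. Proof of the main theorem

Let $X$ be as in Theorem 1.2, with open torus $T$ and model $\mathcal X$.

### §4A. The group $B_X$

By (2.2), there are boundary divisors $D_1,\dots,D_s$ whose vectors $w_j=w(D_j)$ generate $\mathbb Z^r$. So there are $m_1,\dots,m_s\in\mathbb Z^r$, such that
$$z=\prod_{j=1}^s\,(z^{m_j})^{w_j}\qquad\text{for all }z\in T. \tag{4.1}$$
Let $P_j$ be the point that (2.3) attaches to $D_j$, and put $c_{ij}=P_j^{\,m_i}$.

Choose a finite Galois extension $L_1$ of $\mathbb Q$ that contains $K$ and a $\mu$th root of each $c_{ij}$, and is large enough for (2.3) to apply to each $D_j$. Choose a multiple $n$ of $4$ with $L_1\cap\mathbb Q^{\rm ab}\subseteq\mathbb Q(\zeta_n)$, and let $L=L_1(\zeta_n)$. Then $L\cap\mathbb Q^{\rm ab}=\mathbb Q(\zeta_n)$.

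Let $B$ be the finite subgroup of $\operatorname{Br}T$ generated by

- the cyclic algebras $(\chi,z^m)$, where $\chi$ is a character of $\operatorname{Gal}(L/K)$ and $m\in\mathbb Z^r$, and
- the algebras $(z^m,z^{m'})_\mu$, where $m,m'\in\mathbb Z^r$.

Every element of $B$ vanishes at $1\in T$. Put $B_X=B\cap\operatorname{Br}X$.

### §4B. Construction of the point

Let $(x_v)\in X(\mathbb A_K)^{B_X}$. Let $\Sigma_0\supseteq S$ be any finite set of places that is so large that, for $v\notin\Sigma_0$,

- $x_v$ and all points of $T(\mathcal O_v)$ lie in $\mathcal X(\mathcal O_v)$,
- $B_X$ vanishes on $\mathcal X(\mathcal O_v)$, and
- the conclusion of (2.3) holds for each $D_j$ at the primes of $L$ above $v$.

It suffices to find a point of $X(K)$ that is close to $x_v$ for $v\in\Sigma_0\smallsetminus S$, and lies in $\mathcal X(\mathcal O_v)$ for $v\notin\Sigma_0$.

*Step 1. The local data.* Since $X$ is smooth, $T(K_v)$ is dense in $X(K_v)$. So, for $v\in\Sigma_0$, we may replace $x_v$ with a nearby point $z_v\in T(K_v)$, without changing the values of $B_X$. Apply (2.4), and then add further places, with $z_v=1$ at each of them. We obtain a set $\Sigma\supseteq\Sigma_0$ as in (3.1), and points $z_v\in T(K_v)$ for $v\in\Sigma$, such that $z_v\in\mathcal X(\mathcal O_v)$ for $v\notin\Sigma_0$, and
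$$\sum_{v\in\Sigma}\operatorname{inv}_v\beta(z_v)=0\qquad\text{for all }\beta\in B. \tag{4.2}$$

Put $\eta_j=(z_v^{m_j})_{v\in\Sigma}$. Condition (B) of (3.2) is (4.2) for $\beta=(z^{m_i},z^{m_j})_\mu$.

For (A), regard $\eta_j$ as an idele, with component $1$ outside $\Sigma$. By (4.2) for the classes $(\chi,z^{m_j})$, its Artin symbol in $\operatorname{Gal}(L/K)^{\rm ab}$ is trivial. So $\eta_j=a\,N(y)$, for some $a\in K^\times$ and some idele $y$ of $L$. Since $\mathcal O_{L,\Sigma}$ is a principal ideal domain, we may assume $y$ is a unit outside $\Sigma$. Then so is $a$. This is (A).

*Step 2. A first approximation.* Let $U=\prod_{v\in\Sigma}U_v$ be an open subgroup of $K_\Sigma^\times$, with $U_v$ a small neighborhood of $1$ for each finite $v$. By assumption, $\mathcal O_S$ has a unit $\varepsilon$ of infinite order. Replacing it with a power, we may assume $\varepsilon\in U_v$ for all $v\in\Sigma\smallsetminus S$.

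Let $Y_j$, $E$, and $\mathcal P_j$ be given by Theorem 3.2. For $\lambda\in\mathbb Z^r$, put
$$z(\lambda)=(\varepsilon^E)^{\lambda}\prod_{j=1}^sY_j^{\,w_j}\in T(K).$$
By (4.1), this point is close to $z_v$ for every $v\in\Sigma\smallsetminus S$, whatever the value of $\lambda$. In particular, it lies in the open set $\mathcal X(\mathcal O_v)$ for $v\in\Sigma\smallsetminus\Sigma_0$. At a place outside $\Sigma$ that divides none of the $Y_j$, it lies in $T(\mathcal O_v)$, and so in $\mathcal X(\mathcal O_v)$.

*Step 3. The choice of $\lambda$.* It remains to consider a place $v$ under some $\mathfrak P\in\mathcal P_j$. Write $K_v=L_{\mathfrak P}=\mathbb Q_p$, let $d=\operatorname{ord}_{\mathfrak P}(\varepsilon^E-1)$, and put $\tau=Y_j/c_{jj}$. Then $\tau\equiv0 \bmod p^d$. By (3.2) and (4.1),
$$\tau^{-w_j}z(0)=c_{jj}^{\,w_j}\prod_{i\ne j}Y_i^{\,w_i}\equiv\prod_{i=1}^sc_{ij}^{\,w_i}=P_j \bmod p^d .$$
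Lemma 2.3 provides a point $z'=\tau^{w_j}u$ of $\mathcal X(\mathcal O_v)$ with $u\equiv P_j \bmod p^d$. Therefore
$$z'/z(0)\in(1+p^d\mathbb Z_p)^r .$$

Since $p$ is odd, $\varepsilon^E$ topologically generates $1+p^d\mathbb Z_p$. Hence $z'=(\varepsilon^E)^{\lambda_p}z(0)$ for some $\lambda_p\in\mathbb Z_p^r$. As $\mathcal X(\mathcal O_v)$ is open, we have $z(\lambda)\in\mathcal X(\mathcal O_v)$ whenever $\lambda$ is sufficiently close to $\lambda_p$.

The primes $p$ that arise are distinct, so the Chinese Remainder Theorem yields one $\lambda\in\mathbb Z^r$ that works for all of them. Then $z(\lambda)$ is the desired point. This proves Theorem 1.2. ∎

## 5. Applications

### §5A. Proofs of the corollaries

*Proof of Corollary 1.4.* Take $S$ so large that $\#S\ge2$, that $\mathcal X$ is smooth over $\mathcal O_S$, and that $B_X$ vanishes on $\mathcal X(\mathcal O_v)$ for $v\notin S$. Given $x_v\in\mathcal X(\mathcal O_v)$ for $v\notin S$, put $x_v=1\in T$ for $v\in S$. This adelic point is orthogonal to $B_X$, so (1.2) gives the density.

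Surjectivity modulo $\mathfrak q$ follows from Hensel's Lemma. A thin set fails to surject modulo infinitely many primes [Se, §3.6], so $\mathcal X(\mathcal O_S)$ is not thin. ∎

*Proof of Corollary 1.5.* In each case we exhibit an open torus and, if simple connectivity is not assumed, apply (2.2).

(1) The open set $z_1\cdots z_r\ne0$ is a torus. Let $f$ be the given factor of $F|_{z_j=0}$. At a general point of $z_j=f=0$, the other $z_i$ are nonzero, and $\partial F/\partial z_i\ne0$ for some $i\ne j$. So the hypersurface is smooth there, and $z_j$ is a local coordinate. This gives a boundary divisor whose vector is the $j$th standard basis vector.

(2) Let $z_1,\dots,z_r$ be a cluster. By the Laurent phenomenon, the open set where these variables are invertible is a torus. The open set where all except $z_j$ are invertible is defined by the exchange relation $z_jz_j'=f_j$ [BFZ, Lem. 4.1]. Here $f_j$ is a combination of two distinct coprime monomials in the other variables, so it is squarefree and is not a monomial. As in (1), we obtain the $j$th standard basis vector.

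(3) There are six disjoint lines, two of which meet each side of the triangle. (The Weyl group permutes the 45 tritangent planes transitively, and this is clear for the triple usually denoted $\ell_{12},\ell_{34},\ell_{56}$.) Contracting them yields $\mathbb P^2$, and takes the triangle to three lines in general position. The complement of these is a split torus. The vectors of the six contracted lines are $(1,0)$, $(0,1)$, and $(-1,-1)$.

The Markoff surface is the complement of the triangle at infinity in a smooth cubic. The other 24 lines lie in the planes where one coordinate is $\pm2$ or $\pm\sqrt k$, and are defined over $\mathbb Q(\sqrt k,\sqrt{k-4})$.

(4) By [GHK, Prop. 1.3], after blowing up nodes of $D$, the pair $(Y,D)_{\overline K}$ is obtained from a toric surface by blowing up smooth points of its boundary. So $Y\smallsetminus D$ contains an open torus, which is defined and split over a finite extension of $K$. ∎

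### §5B. Elementary matrices

We return to the surface
$$X_c\colon\ xyz=c-x-y\qquad(c\in K^\times).$$
It is smooth, and is covered by (1.5)(1). The complement of the torus $T=\{xy\ne0\}$ consists of the two lines $(x,y)=(0,c)$ and $(x,y)=(c,0)$.

**(5.1) Lemma.** *If $S$ contains a place that is not complex, then $X_c(\mathbb A_K)^{\operatorname{Br}X_c}$ maps onto $X_c(\mathbb A_K^S)$.*

*Proof.* Modulo $\operatorname{Br}K$, every element of $\operatorname{Br}T$ has the form
$$(\chi_1,x)+(\chi_2,y)+k\,(x/c,y/c)_\mu ,$$
where $\chi_1,\chi_2$ are characters of the absolute Galois group and $k\in\mathbb Z$. Its residues along the two lines are $\chi_1$ and $\chi_2$, up to sign. So $\operatorname{Br}X_c/\operatorname{Br}K$ is generated by $(x/c,y/c)_\mu$. At a place that is not complex, this class takes every value in $\frac1\mu\mathbb Z/\mathbb Z$ on $T(K_v)$. So the component at such a place of $S$ can be chosen to make the sum of the invariants zero. ∎

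**(5.2) Example.** Let $K=\mathbb Q$, $S=\{\infty\}$, and $c=1$. If the conclusion of (1.2) held, then (5.1) would imply that the integer solutions of $xyz=1-x-y$ are Zariski dense. However, if $|x|,|y|,|z|\ge2$, then $|xyz|>1+|x|+|y|$. So the solutions lie on finitely many curves, and the assumption on units is needed (cf. [Hp1]).

**(5.3) Example.** We show how bounded generation fits into this picture. Assume that $\mathcal O_S$ has infinitely many units, and that $S$ contains a place that is not complex. Let $g\in\mathrm{SL}(2,\mathcal O_S)$ have lower left entry $c$. After one elementary operation, we may assume $c\ne0$. Consider the equation
$$E_{1,2}(a)\,E_{2,1}(x)\,E_{1,2}(z)\,E_{2,1}(y)\,E_{1,2}(b)=g .$$
The lower left entry gives $x+y+xyz=c$. Over $K$, the remaining entries merely determine $a$ and $b$. So the equation defines a model of $X_c$.

This model has a point over each $\mathcal O_v$ with $v\notin S$. Indeed, choose $y$ so that the lower left entry of $g\,E_{2,1}(-y)$ is a unit, and take $b=0$. By (1.2) and (5.1), the model has an $\mathcal O_S$-point. Thus, for these rings, the bounded generation of $\mathrm{SL}(2,\mathcal O_S)$ by elementary matrices is a special case of Theorem 1.2.

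## References

[BFZ] A. Berenstein, S. Fomin, and A. Zelevinsky, *Cluster algebras III: Upper bounds and double Bruhat cells*, Duke Math. J. **126** (2005), 1–52.

[CX] Y. Cao and F. Xu, *Strong approximation with Brauer–Manin obstruction for toric varieties*, Ann. Inst. Fourier **68** (2018), 1879–1908.

[CK] D. Carter and G. Keller, *Bounded elementary generation of $\mathrm{SL}_n(\mathcal O)$*, Amer. J. Math. **105** (1983), 673–687.

[Co] S. Coccia, *The Hilbert property for integral points of affine smooth cubic surfaces*, J. Number Theory **200** (2019), 353–379.

[CTS] J.-L. Colliot-Thélène and A. N. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.

[CTWX] J.-L. Colliot-Thélène, D. Wei, and F. Xu, *Brauer–Manin obstruction for Markoff surfaces*, Ann. Sc. Norm. Super. Pisa Cl. Sci. **21** (2020), 1257–1313.

[CTX] J.-L. Colliot-Thélène and F. Xu, *Brauer–Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms*, Compos. Math. **145** (2009), 309–363.

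[CW] G. Cooke and P. Weinberger, *On the construction of division chains in algebraic number rings, with applications to $\mathrm{SL}_2$*, Comm. Algebra **3** (1975), 481–524.

[CZ] P. Corvaja and U. Zannier, *On the Hilbert property and the fundamental group of algebraic varieties*, Math. Z. **286** (2017), 579–602.

[FI] J. Friedlander and H. Iwaniec, *Opera de Cribro*, Amer. Math. Soc., 2010.

[GMS] A. Ghosh, C. Meiri, and P. Sarnak, *Commutators in $\mathrm{SL}_2$ and Markoff surfaces I*, arXiv:2110.11030.

[GS] A. Ghosh and P. Sarnak, *Integral points on Markoff type cubic surfaces*, Invent. Math. **229** (2022), 689–749.

[GHK] M. Gross, P. Hacking, and S. Keel, *Mirror symmetry for log Calabi–Yau surfaces I*, Publ. Math. IHÉS **122** (2015), 65–168.

[GM] R. Gupta and M. R. Murty, *A remark on Artin's conjecture*, Invent. Math. **78** (1984), 127–130.

[Ha] D. Harari, *Méthode des fibrations et obstruction de Manin*, Duke Math. J. **75** (1994), 221–260.

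[Hp1] Y. Harpaz, *Geometry and arithmetic of certain log K3 surfaces*, Ann. Inst. Fourier **67** (2017), 2167–2200.

[Hp2] Y. Harpaz, *Integral points on log K3 surfaces*, J. Eur. Math. Soc. **21** (2019), 627–664.

[Le] H. W. Lenstra, Jr., *Miller's primality test*, Inform. Process. Lett. **8** (1979), 86–88.

[LM] D. Loughran and V. Mitankin, *Integral Hasse principle and strong approximation for Markoff surfaces*, Int. Math. Res. Not. (2021), 14086–14122.

[MRS] A. V. Morgan, A. S. Rapinchuk, and B. Sury, *Bounded generation of $\mathrm{SL}_2$ over rings of $S$-integers with infinitely many units*, Algebra Number Theory **12** (2018), 1949–1974.

[Mo] D. W. Morris, *Bounded generation of $\mathrm{SL}(n,A)$ (after D. Carter, G. Keller, and E. Paige)*, New York J. Math. **13** (2007), 383–421.

[MM] M. R. Murty and V. K. Murty, *A variant of the Bombieri–Vinogradov theorem*, in *Number Theory (Montreal, 1985)*, CMS Conf. Proc. **7**, Amer. Math. Soc., 1987, 243–272.

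[Se] J.-P. Serre, *Topics in Galois Theory*, 2nd ed., A K Peters, 2008.

[We] D. Wei, *Strong approximation for a toric variety*, Acta Math. Sin. (Engl. Ser.) **37** (2021), 95–103.
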